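\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Li}{{\rm Li}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Hess}{{\rm Hess}}

\title[Polylogarithms and Borcherds products]{Functional equations for polylogarithms from Borcherds products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\leq 7$ we construct functional equations for the classical $n$-logarithm which do not follow from equations in fewer than $n$ variables. The equations of Kummer and Gangl in weights 5, 6 and 7 have two variables. Ours have coefficients $\pm 1,$ and their arguments are Hecke translates of a single function $\lambda$ on an orthogonal Shimura variety of dimension 14, for which both $\lambda$ and $1-\lambda$ are Borcherds products. We bound the number of variables from below by an infinitesimal invariant of functional equations, with values in $\Omega^n\otimes\Omega^n.$ Restricting $\lambda$ to modular curves, we also show that the equation $x+y=1$ can have $\gg r^6$ non-constant solutions in a group of rank $r$ in a complex function field.
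\end{abstract}

\maketitle

\section{Introduction}

Let $\Li_m(x)=\sum_{k\geq 1}x^k/k^m$ be the $m$-logarithm, and let
$$
\Lc_m(x):=\Re_m\Big(\sum_{j=0}^{m-1}\frac{2^jB_j}{j!}\log^j|x|\cdot \Li_{m-j}(x)\Big)
$$
be its single-valued version \cite{zag}. Here the $B_j$ are the Bernoulli numbers, and $\Re_m$ is the real part for odd $m$ and the imaginary part for even $m.$ For $m\geq 2,$ this function is continuous on $\mathbb{P}^1(\C)$ and vanishes at $0$ and $\infty.$ The dilogarithm satisfies the five-term equation, which has two variables, and the trilogarithm satisfies Goncharov's equation, which has three \cite{gon}. These equations tie $\Lc_2$ and $\Lc_3$ to $K$-theory, and it is an old problem to find their counterparts in higher weight. Kummer \cite{kum} found equations in two variables up to weight 5. Some 150 years later Gangl, with the aid of a computer, found equations in weights 6 and 7, again in two variables \cite{gan1}, \cite{gan2}. The equations in many variables given in these weights by Charlton, Gangl and Radchenko \cite{cgr} involve multiple polylogarithms. As far as we know, it has been open for each $n\geq 5$ whether $\Lc_n$ by itself satisfies an equation which needs $n$ variables.

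We answer this question affirmatively for $n=5,$ $6$ and $7.$ First the question has to be made precise, since by adding up copies of one equation we can produce as many variables as we like. For a field $F\supseteq \C,$ let $\E_n(F)$ be the kernel of the map
$$
\Q[F\setminus\{0,1\}]\to (F^{\times}/\C^{\times})^{\otimes (n-2)}\otimes \Lambda^2(F^{\times}/\C^{\times})
$$
which sends $[x]$ to $x^{\otimes(n-2)}\otimes (x\wedge(1-x)).$ Membership in $\E_n(F)$ is Zagier's criterion for a functional equation of weight $n$ \cite{zag}, with the constants ignored. We put
$$
\E_n^{<}(F):=\sum_{F'}\E_n(F'),
$$
where $F'$ runs over the fields $\C\subseteq F'\subseteq F$ of transcendence degree less than $n$ over $\C.$ This subspace contains everything that can be derived, by substitutions and linear combinations, from equations with algebraic arguments in fewer than $n$ variables. We are looking for equations outside of it.

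In \textsection\ref{sec-lambda}, we construct a modular function $\lambda$ for a lattice of signature $(14,2),$ such that the divisors of both $\lambda$ and $1-\lambda$ consist of hyperplanes orthogonal to vectors of the dual lattice. In \textsection\ref{sec-neighbours}, we let the lattice vary over the overlattices of a fixed one. These correspond to the maximal isotropic subspaces of a finite quadratic space. Such subspaces fall into two families, and a small number of vectors cannot tell the two families apart. This is the source of the functional equations.

In order to show that the equations need many variables, we define in \textsection\ref{sec-inf} a map
$$
\Delta_n:\E_n(F)\to \Omega^n_F\otimes_F\Omega^n_F,
$$
using the second order neighbourhood of the diagonal. It vanishes on $\E_n^{<}(F),$ and we give a formula for it in local coordinates. In \textsection\ref{sec-proof}, we put these together and prove our main theorem.

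\begin{theorem}\label{thm1}
Let $2\leq n\leq 7$ and let $p$ be an odd prime. Let $W$ run over the maximal isotropic subspaces of the split quadratic space of dimension $2n+2$ over $\mathbb{F}_p,$ and let $\varepsilon(W)$ be $1$ on one of their two families and $-1$ on the other. There are a complex variety $X$ of dimension 14 and non-constant rational functions $\lambda_W$ on $X$ with the following properties.

{\rm (i)} For all $2\leq m\leq n,$ we have
$$
\sum_W\varepsilon(W)\,\Lc_m(\lambda_W)=0
$$
on the open set where all the $\lambda_W$ and $1-\lambda_W$ are invertible.

{\rm (ii)} The element $\xi:=\sum_W\varepsilon(W)[\lambda_W]$ lies in $\E_n(\C(X)),$ but it does not lie in $\E_n^{<}(F)$ for any field $F\supseteq \C(X).$
\end{theorem}

In particular, the equations of Kummer and Gangl, together with all other equations in at most $n-1$ variables, do not generate the functional equations of weight $n,$ for $n=5,$ $6,$ $7.$ Our equations are long: they have $2\prod_{i=1}^{n}(p^i+1)$ terms. On the other hand, their proof needs no machine computation. The construction stops at weight 7 because the lattice has rank 16, and we do not prove that these equations generate all the others.

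The function $\lambda$ also gives information on the unit equation. Let $C$ be a complex curve and let $\C^{\times}\subseteq G\subseteq\C(C)^{\times}$ be a group such that $G/\C^{\times}$ has rank $r.$ Then $x+y=1$ has at most $9^r$ non-constant solutions in $G$ \cite{zan}, \cite{ez}. Cross-ratios on the projective line give examples with about $r^3$ solutions. In \textsection\ref{sec-unit}, we prove the following.

\begin{theorem}\label{thm2}
There is a constant $c>0$ such that for every large $r$ there are a modular curve $C$ and a group $\C^{\times}\subseteq G\subseteq\C(C)^{\times},$ with $G/\C^{\times}$ of rank at most $r,$ in which $x+y=1$ has at least $cr^6$ non-constant solutions.
\end{theorem}

{\bf Notation.} Multiplicative groups are tensored with $\Q$ whenever they appear in a tensor or exterior product. K\"{a}hler differentials are relative to $\C.$ For a lattice $M,$ we let $M^*$ denote its dual and put $M_l:=M\otimes\Z_l.$ The {\it norm} of a vector $v$ is $(v,v).$ We put $Q(v):=(v,v)/2,$ and write $s_v$ for the reflection in $v.$ The hyperbolic plane is denoted by $U,$ and the root lattices $E_8$ and $D_4$ are positive definite. A subspace is called {\it isotropic} if the quadratic form vanishes identically on it.

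\section{The function $\lambda$}\label{sec-lambda}

\subsection{The modular variety}\label{setup}
Let
$$
L:=U\oplus U\oplus E_8\oplus D_4,\qquad V:=L\otimes\Q.
$$
This is an even lattice of signature $(14,2)$ and determinant 4. We let $e,$ $f$ be the standard isotropic basis of the first copy of $U.$ The group $L^*/L$ consists of $0$ and three elements $\gamma_1,$ $\gamma_2,$ $\gamma_3$ of order two, which we number in an arbitrary way. The vectors in the classes $\gamma_i$ have odd norm. The product of two such vectors lies in $\Z$ if their classes agree, and in $\frac12+\Z$ otherwise.

Let $\D$ be one of the two components of
$$
\{[z]\in\mathbb{P}(V\otimes\C)\;:\;(z,z)=0,\ (z,\bar z)<0\}.
$$
A vector $v\in V$ of positive norm cuts out a smooth connected hypersurface $v^{\perp}$ in $\D.$ Since $s_v$ fixes $v^{\perp},$ it preserves $\D.$ For an even lattice $M$ which spans $V,$ let $O^+(M)$ be the group of isometries of $M$ which preserve $\D,$ and let $\Gamma(M)$ be the subgroup which acts trivially on $M^*/M.$ The hypersurfaces $v^{\perp},$ for $v\in M^*$ of norm 1, form a locally finite family. We will use the following known results.

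(a) The quotient $\Gamma(M)\backslash\D$ is a normal quasi-projective variety of dimension 14, with a normal compactification whose boundary has dimension at most one \cite{bb}. Therefore a $\Gamma(M)$-invariant meromorphic function on $\D$ is a rational function on this quotient, and it is constant if it is holomorphic.

(b) Since $L$ contains $U\oplus U,$ two primitive vectors of $L^*$ with the same norm and the same class in $L^*/L$ are equivalent under $\Gamma(L).$ This is Eichler's criterion \cite[Proposition 3.3]{ghs}. Since $L$ contains $U\oplus U\oplus E_8,$ the only characters of $\Gamma(L)$ are $1$ and $\det$ \cite[Theorem 1.7]{ghs}.

(c) Let ${\rm SL}_2(\Z)$ act on the space with basis $\{\mathfrak{e}_\gamma\}_{\gamma\in L^*/L}$ by the Weil representation. For our lattice, the standard generators act by
$$
T\mathfrak{e}_{\gamma}=(-1)^{(\gamma,\gamma)}\mathfrak{e}_{\gamma},\qquad S\mathfrak{e}_{\gamma}=-\frac12\sum_{\delta\in L^*/L}(-1)^{2(\gamma,\delta)}\mathfrak{e}_{\delta}.
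$$
Let $\sum c_{\gamma}(t)q^t\mathfrak{e}_{\gamma}$ be a weakly holomorphic modular form of weight $-6$ for this representation, with integer coefficients and with $c_0(0)=0.$ By Borcherds' theorem \cite[Theorem 13.3]{bor}, there is a meromorphic function on $\D$ which transforms under $\Gamma(L)$ by a character and has divisor
$$
\frac12\sum_{v\in L^*,\;Q(v)>0}c_v(-Q(v))\cdot v^{\perp}.
$$

\subsection{The three-term relation}
Let $R_i$ be the set of vectors of norm 1 in the class $\gamma_i,$ and put $H_i:=\sum_{v\in R_i/\pm1}v^{\perp}.$ The three divisors $H_i$ are non-zero, and no two of them have a common component.

\begin{proposition}\label{lambda}
There is a unique $\Gamma(L)$-invariant meromorphic function $\lambda$ on $\D$ such that
$$
{\rm div}(\lambda)=H_1-H_2,\qquad {\rm div}(1-\lambda)=H_3-H_2.
$$
\end{proposition}

\begin{proof}
Both $S$ and $T$ act on $\mathfrak{e}_{\gamma_1}-\mathfrak{e}_{\gamma_2}$ by $-1.$ The Dedekind function satisfies $\eta^{12}(\tau+1)=-\eta^{12}(\tau)$ and $\eta^{12}(-1/\tau)=-\tau^6\eta^{12}(\tau).$ Therefore (c) applies to
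\begin{equation}\label{input}
\eta^{-12}\cdot(\mathfrak{e}_{\gamma_1}-\mathfrak{e}_{\gamma_2})=(q^{-1/2}+12q^{1/2}+\cdots)(\mathfrak{e}_{\gamma_1}-\mathfrak{e}_{\gamma_2}),
\end{equation}
and gives a function $\psi$ with divisor $H_1-H_2.$ If $v\in L$ has norm 2, then $s_v\in\Gamma(L),$ and $\psi$ is finite and non-zero at a general point of $v^{\perp}.$ So the character of $\psi$ takes the value 1 on $s_v,$ and it is trivial by (b). In the same way, we obtain an invariant function $\psi'$ with divisor $H_3-H_2.$

Now let $v\in R_3.$ The reflection $s_v(w)=w-2(v,w)v$ preserves $L$ and interchanges $\gamma_1$ and $\gamma_2.$ The invariant function $\psi\cdot(\psi\circ s_v)$ has neither zeros nor poles, so it is a non-zero constant. Its restriction to $v^{\perp}$ is that of $\psi^2.$ Hence $\psi$ is a non-zero constant on $v^{\perp}.$ All norms in $L^*$ are integers, so the vectors of $R_3$ are primitive, and by (b) this constant does not depend on $v.$ Dividing $\psi$ by it, we obtain a function $\lambda$ which is equal to 1 on $H_3.$

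The invariant function $(1-\lambda)/\psi'$ is then holomorphic. It is therefore a constant, which is non-zero since $\lambda\neq 1.$ This gives the divisor of $1-\lambda.$ Finally, the first condition in the statement determines $\lambda$ up to a scalar, and the second one determines the scalar.
\end{proof}

The proposition applies to any lattice in $V$ which is isometric to $L,$ with any numbering of its three non-zero classes. By uniqueness, the construction is compatible with isometries which preserve $\D$ and the numbering. Uniqueness also gives the following.

\begin{corollary}\label{triality}
If $g\in O^+(L)$ permutes $\gamma_1,$ $\gamma_2,$ $\gamma_3$ cyclically, then $\lambda\circ g$ is equal to $1/(1-\lambda)$ or to $1-1/\lambda.$ In particular, $h\cdot(h\circ g)\cdot(h\circ g^2)=-1,$ for $h=\lambda$ and for $h=1-\lambda.$
\end{corollary}

\begin{remark*}
The lattice $L$ is isometric to $U\oplus U\oplus D_{12}.$ Relations among the special divisors for the lattices $U\oplus U\oplus D_k$ were studied by Gritsenko \cite{gri} and by Laza and O'Grady \cite{lo}. Linear relations among Borcherds products are known in smaller dimension, see for example \cite{kon} and \cite{ww}. For us, the point is that the rank of $L$ is large.
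\end{remark*}

\section{Neighbouring lattices}\label{sec-neighbours}

From here through \textsection\ref{sec-proof}, we fix $n$ and $p$ as in Theorem \ref{thm1}.

\subsection{Construction of $\lambda_W$}\label{construction}
The quadratic space $\bar L:=L/pL$ has dimension 16 and square determinant, so it is split. Since $n+1\leq 8,$ we can choose an isotropic subspace $Y\subseteq\bar L$ of dimension $n+1.$ Let $N\subseteq L$ be the inverse image of $Y^{\perp},$ and let
$$
X:=\Gamma(N)\backslash\D.
$$
By Hensel's lemma, $L_p$ has a hyperbolic basis $e_1,f_1,\dots,e_8,f_8$ such that $f_1,\dots,f_{n+1}$ reduce to a basis of $Y.$ Then $A:=N_p^*/N_p$ is an $\mathbb{F}_p$-space with basis $e_i,$ $f_i/p,$ for $i\leq n+1.$ With the quadratic form $pQ \bmod p,$ it is a split space of dimension $2n+2.$ Since $N_l=L_l$ for $l\neq p,$ we have
$$
N^*/N=L^*/L\oplus A.
$$
We denote the class of $v\in N^*$ by $(\gamma(v),\bar v).$

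The subspace $W_0:=L_p/N_p$ of $A$ is maximal isotropic. For any maximal isotropic subspace $W,$ we put $\varepsilon(W):=(-1)^{\dim W/(W\cap W_0)}.$ Recall that every reflection of $A$ reverses this sign, and that an isotropic subspace of dimension $n$ lies in exactly two maximal ones, which have opposite signs.

The lattice
$$
L_W:=\{v\in N^*\;:\;\gamma(v)=0,\ \bar v\in W\}
$$
is even, and its dual is $\{v\in N^*:\bar v\in W\}.$ So $\gamma$ identifies its discriminant form with that of $L.$ An even indefinite lattice, whose rank exceeds the number of generators of its discriminant group by at least two, is determined by its signature and discriminant form \cite[Corollary 1.13.3]{nik}. Therefore $L_W\simeq L.$ We let $\lambda_W$ be the function attached to $L_W$ by Proposition \ref{lambda}, with the numbering of the classes given by $\gamma.$ Since $\Gamma(N)\subseteq\Gamma(L_W),$ it is a rational function on $X.$

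Let $R$ be the set of vectors of norm 1 in $N^*.$ For $v\in R,$ we have $\gamma(v)\neq 0,$ because $Q(v)\notin\Z_2.$ We let $(\mu(v),\mu'(v))$ be $(1,0),$ $(-1,-1)$ or $(0,1),$ according as $\gamma(v)$ is $\gamma_1,$ $\gamma_2$ or $\gamma_3.$ All zeros and poles of $\lambda_W$ and $1-\lambda_W$ lie on the hypersurfaces $v^{\perp}$ with $v\in R,$ and the orders along these are
\begin{equation}\label{orders}
\ord_v(\lambda_W)=\mu(v)\mathbf{1}_W(\bar v),\qquad \ord_v(1-\lambda_W)=\mu'(v)\mathbf{1}_W(\bar v).
\end{equation}
Here $\mathbf{1}_W$ is the characteristic function of $W.$

\begin{lemma}\label{approx}
{\rm (i)} $\Gamma(L)$ acts transitively on the isotropic subspaces of $\bar L$ of dimension $n+1.$

{\rm (ii)} There is an element $g\in O^+(L)$ which is congruent to $1$ modulo $p^2$ and permutes $\gamma_1,$ $\gamma_2,$ $\gamma_3$ cyclically.
\end{lemma}

\begin{proof}
Let $h_2$ and $h_p$ lie in the commutator subgroups of $O(L_2)$ and $O(L_p).$ They lift to the spin group. Since $V$ is indefinite, the rational points of the spin group are dense in its finite adelic points \cite[Theorem 7.12]{pr}. Its group of real points is connected, and hence preserves $\D.$ So there is $g\in O^+(L)$ which acts as $h_2$ on $L^*/L$ and is congruent to $h_p$ modulo $p^2.$

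For (ii), we take $h_p=1$ and let $h_2$ be the commutator of the reflections in a vector of $R_1$ and a vector of $R_2.$

For (i), we take $h_2=1.$ The map $O(L_p)\to O(\bar L)$ is surjective, since reflections lift. So the image of $\Gamma(L)$ contains the commutator subgroup of $O(\bar L),$ which is the joint kernel of the determinant and the spinor norm. This image also contains a reflection. The stabilizer of $Y$ in $O(\bar L)$ contains an element of determinant 1 and non-trivial spinor norm, namely $e_1\mapsto te_1,$ $f_1\mapsto t^{-1}f_1$ for a non-square $t.$ Hence the orbits of $Y$ under $\Gamma(L)$ and $O(\bar L)$ agree, and the statement follows from Witt's theorem.
\end{proof}

By part (i), two choices of $Y$ give signed collections $\{\lambda_W\}$ which differ by an automorphism of $\D$ in $\Gamma(L).$ We may therefore choose $Y$ anew in each of the arguments below.

\begin{lemma}\label{swap}
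There are $s\in O^+(N)$ and a reflection $\bar s$ of $A$ such that $\lambda_{\bar sW}\circ s=\lambda_W,$ for all $W.$
\end{lemma}

\begin{proof}
We may assume that $Y$ contains the image of $f.$ Then $y:=pe+f$ lies in $N,$ and we have $Q(y)=p$ and $y/p\in N^*.$ The reflection $s(w):=w-(y,w)y/p$ preserves $N$ and $\D.$ It acts trivially on the summand $L^*/L$ of $N^*/N,$ and it acts on $A$ as the reflection $\bar s$ in the class of $y/p.$ So it maps $L_W$ to $L_{\bar sW}$ and preserves the numbering of the classes.
\end{proof}

\subsection{Vanishing of the symbol}
Let $\mathcal{U}\subseteq\C(X)^{\times}\otimes\Q$ be the finite dimensional space spanned by all the $\lambda_W$ and $1-\lambda_W.$ We first check that it contains no non-trivial constants.

\begin{lemma}\label{dual}
The linear forms $\ord_v,$ for $v\in R,$ span the dual of $\mathcal{U}.$
\end{lemma}

\begin{proof}
Let $h$ be a product of integer powers of the $\lambda_W$ and $1-\lambda_W,$ with $\ord_v(h)=0$ for all $v\in R.$ We need to show that $h$ is a root of unity. It is a constant, by \textsection\ref{setup}(a). Let $g$ be as in Lemma \ref{approx}(ii). It preserves $N,$ and $(g-1)N_p^*\subseteq pL_p\subseteq N_p.$ So it acts trivially on $A$ and preserves every $L_W.$ Corollary \ref{triality}, applied to these lattices, gives $h^3=h\cdot(h\circ g)\cdot(h\circ g^2)=\pm1.$
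\end{proof}

\begin{proposition}\label{symbol}
Let $1\leq m\leq n.$ For each $i\leq m,$ let either $h_{i,W}=\lambda_W$ for all $W,$ or $h_{i,W}=1-\lambda_W$ for all $W.$ Then
$$
\sum_W\varepsilon(W)\,h_{1,W}\otimes\cdots\otimes h_{m,W}=0
$$
in $\mathcal{U}^{\otimes m}.$ In particular, $\xi\in\E_n(\C(X)).$
\end{proposition}

\begin{proof}
By Lemma \ref{dual}, it suffices to evaluate $\ord_{v_1}\otimes\cdots\otimes\ord_{v_m}$ on this tensor, for $v_1,\dots,v_m\in R.$ By (\ref{orders}), the result is a multiple of
$$
\sum_{W\supseteq B}\varepsilon(W),
$$
where $B\subseteq A$ is the span of $\bar v_1,\dots,\bar v_m.$ The space $B^{\perp}$ has dimension at least $n+2,$ so it contains a vector which is not isotropic. The reflection in this vector fixes $B$ and reverses all the signs. Therefore the sum is 0.
\end{proof}

\begin{remark*}
For $m=1,$ this is a form of the multiplicative Hecke symmetry of Borcherds products studied by Heim and Murase \cite{hm}. The cancellation in the proof is familiar from the theta correspondence, where theta series of degree smaller than the Witt index are annihilated by suitable Hecke operators of the orthogonal group; compare \cite{ral}.
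\end{remark*}

\section{The infinitesimal invariant of a functional equation}\label{sec-inf}

\subsection{Construction of $\Delta_n$}
Let $F\supseteq\C$ be a field and let $J$ be the kernel of the multiplication map $F\otimes_{\C}F\to F.$ We regard $J/J^3$ as an $F$-space through the first factor, and put $\partial x:=1\otimes x-x\otimes 1.$ Since $F$ is a filtered union of smooth $\C$-algebras, $J^2/J^3$ is the symmetric square of $J/J^2=\Omega^1_F.$ The formula
$$
\log^{\circ}(x):=\log(x^{-1}\otimes x)=\frac{\partial x}{x}-\frac{(\partial x)^2}{2x^2}
$$
defines a homomorphism $F^{\times}/\C^{\times}\to J/J^3.$ It is the logarithm relative to a splitting of a nilpotent thickening, as in \cite[\textsection 3.2]{unv}. For $x\neq 0,1,$ we put
\begin{equation}\label{theta}
\theta(x):=-\log^{\circ}(1-x)-\frac{x}{1-x}\log^{\circ}(x)=\frac{(\partial x)^2}{2x(1-x)^2}\in J^2/J^3.
\end{equation}
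Up to the factor $1-x,$ this is the entropy expression which appears in Cathelineau's infinitesimal polylogarithmic complexes \cite{cat}. Its second order term is the information function of Dar\'{o}czy and Maksa \cite{dm}.

\begin{lemma}\label{second-order}
If $\zeta=\sum c_i[x_i]\in\E_n(F),$ then the element
$$
\Theta(\zeta):=\sum c_i\,\log^{\circ}(x_i)^{\otimes(n-1)}\otimes\theta(x_i)
$$
of $(J/J^3)^{\otimes_F n}$ lies in $(J^2/J^3)^{\otimes_F n}.$
\end{lemma}

\begin{proof}
The tensor $\sum c_i\,x_i^{\otimes(n-1)}\otimes(1-x_i)\in(F^{\times}/\C^{\times})^{\otimes n}$ is symmetric in its first $n-1$ factors. Since $\zeta\in\E_n(F),$ it is also symmetric in the last two. So it is totally symmetric. By the first expression in (\ref{theta}), $\Theta(\zeta)$ is then totally symmetric as well. By the second expression, it vanishes when its last factor is projected to $J/J^2.$ The same is therefore true for each of its factors.
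\end{proof}

The space $\bigoplus_k\Omega^k_F\otimes_F\Omega^k_F$ is a commutative algebra under the product
$$
(\alpha\otimes\beta)\cdot(\alpha'\otimes\beta'):=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').
$$
We map $J^2/J^3$ to this algebra by
\begin{equation}\label{polarize}
\partial x\cdot\partial y\mapsto dx\otimes dy+dy\otimes dx.
\end{equation}
Applying this map to each factor of $\Theta(\zeta)$ and multiplying, we obtain
$$
\Delta_n(\zeta)\in\Omega^n_F\otimes_F\Omega^n_F.
$$

\begin{proposition}\label{obstruction}
Let $F_0\subseteq F$ be fields containing $\C,$ and let $\zeta\in\E_n(F_0).$ If $\zeta\in\E_n^{<}(F),$ then $\Delta_n(\zeta)=0$ in $\Omega^n_{F_0}\otimes_{F_0}\Omega^n_{F_0}.$
\end{proposition}

\begin{proof}
The map $\Delta_n$ is linear and is compatible with extensions of fields. Since $\Omega^n_{F'}=0$ when $F'$ has transcendence degree less than $n,$ it vanishes on $\E_n^{<}(F).$ Finally, $F\otimes_{F_0}\Omega^1_{F_0}\to\Omega^1_F$ is injective, because the characteristic is 0.
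\end{proof}

\subsection{Explicit computation of $\Delta_n$}
Suppose that $F$ consists of meromorphic functions on a connected open set with coordinates $z_1,\dots,z_d,$ where $d\geq n.$ We put
$$
\Hess(h):=\sum_{i,j}\frac{\partial^2h}{\partial z_i\partial z_j}\,dz_i\otimes dz_j,
$$
and
$$
\kappa(x):=\frac{x}{(1-x)^2}\,(d\log x\otimes d\log x)\cdot\Hess(\log x)^{n-1}.
$$

\begin{lemma}\label{formula}
For $\zeta=\sum c_i[x_i]\in\E_n(F),$ the meromorphic tensor defined by $\Delta_n(\zeta)$ is $\sum c_i\,\kappa(x_i).$
\end{lemma}

\begin{proof}
The $F$-linear map $a\otimes b\mapsto a\,\Hess(b)$ on $F\otimes_{\C}F$ vanishes on $J^3,$ since $\Hess$ is a differential operator of order two. On $J^2/J^3,$ it is given by (\ref{polarize}). It sends $\log^{\circ}(x)$ to
$$
\frac{\Hess(x)}{x}-\frac{dx\otimes dx}{x^2}=\Hess(\log x),
$$
and it sends $\theta(x)$ to $dx\otimes dx/(x(1-x)^2).$ The statement follows by applying it to each factor of $\Theta(\zeta).$
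\end{proof}

Let $\kappa_0(x)$ be the coefficient of $(dz_1\wedge\cdots\wedge dz_n)^{\otimes 2}$ in $\kappa(x),$ and let $Z$ be the locus $z_1=\cdots=z_n=0.$

\begin{lemma}\label{residue}
Let $x=w\prod_{i\in I}z_i,$ with $I\subseteq\{1,\dots,n\}.$ Suppose that $w$ and $1-x$ are holomorphic and nowhere zero. Then $z_1\cdots z_n\,\kappa_0(x)$ is holomorphic. Its restriction to $Z$ is $(-1)^{n-1}n!\,w$ if $I=\{1,\dots,n\},$ and is 0 otherwise.
\end{lemma}

\begin{proof}
We may discard the $dz_j$ with $j>n.$ Let $\omega_i:=dz_i/z_i$ for $i\in I,$ and $\omega_i:=dz_i$ for the other $i\leq n.$ Both
$$
d\log x=\sum_{i\in I}\omega_i+d\log w\quad\text{and}\quad\Hess(\log x)=-\sum_{i\in I}\omega_i\otimes\omega_i+\Hess(\log w)
$$
have holomorphic coefficients with respect to the $\omega_i.$ So $\kappa(x)=xh\cdot(\omega_1\wedge\cdots\wedge\omega_n)^{\otimes2}$ for a holomorphic function $h,$ and
$$
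z_1\cdots z_n\,\kappa_0(x)=wh\prod_{i\leq n,\;i\notin I}z_i.
$$
It remains to compute $h$ on $Z$ when $I=\{1,\dots,n\}.$ In this case $x$ vanishes on $Z,$ and so do the coefficients of $d\log w$ and $\Hess(\log w)$ with respect to the $\omega_i.$ The value of $h$ is then given by
$$
\Big(\sum_{i,j}\omega_i\otimes\omega_j\Big)\Big(-\sum_k\omega_k\otimes\omega_k\Big)^{n-1}=(-1)^{n-1}n!\,(\omega_1\wedge\cdots\wedge\omega_n)^{\otimes 2}.
$$
This proves the lemma.
\end{proof}

\begin{example}
Let $n=2,$ and consider the five-term equation
$$
[z_1]+[z_2]-[z_1z_2]-\Big[\frac{z_1(1-z_2)}{1-z_1z_2}\Big]-\Big[\frac{z_2(1-z_1)}{1-z_1z_2}\Big]
$$
near the origin. Only one of its arguments vanishes on both axes. So $\Delta_2$ is non-zero on it, and it does not follow from equations in one variable. For $\xi,$ there will be two such arguments, and we will need to check that their contributions do not cancel.
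\end{example}

\section{The functional equation and the proof of the Theorem}\label{sec-proof}

\subsection{The functional equation}
We follow the inductive argument behind Zagier's criterion \cite{zag}, keeping track of the constants. We first recall the shape of $d\Lc_m.$ Let $t$ be a formal variable, and put $u:=\log|x|$ and $b(t):=t/(2\sinh t).$ Let $P(t):=\sum_{m\geq1}\Li_m(x)t^{m-1}.$ By the definition of $\Lc_m,$ the coefficient of $t^{m-1}$ in
$$
\Phi:=b(ut)\big(e^{-ut}P(t)+e^{ut}\bar P(-t)\big)
$$
is $\Lc_m(x)$ for odd $m,$ and $i\Lc_m(x)$ for even $m.$ Since $dP=tP\,d\log x-d\log(1-x),$ we have
\begin{align*}
d\Phi={}&t\,\Phi\cdot\Big(\frac{b'(ut)}{b(ut)}\,du+i\,d\arg x\Big)\\
&-b(ut)\big(e^{-ut}d\log(1-x)+e^{ut}d\log(1-\bar x)\big).
\end{align*}
Therefore $d\Lc_m(x)$ is a linear combination, with constant coefficients, of the forms
\begin{gather}
\log^{m-1-j}|x|\cdot\Lc_j(x)\cdot d\log x\qquad(1\leq j\leq m-1),\label{type1}\\
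\log^{m-1}|x|\cdot d\log(1-x),\label{type2}
\end{gather}
and their complex conjugates.

\begin{proof}[Proof of Theorem \ref{thm1}{\rm (i)}]
Let $\D'$ be the complement in $\D$ of the hypersurfaces $v^{\perp},$ for $v\in R.$ It is connected. Let $m\geq1$ and $k\geq0$ satisfy $m+k\leq n,$ and let $\varphi_1,\dots,\varphi_k:\mathcal{U}\to\C$ be linear. We prove, by induction on $m,$ that the function
$$
\Psi:=\sum_W\varepsilon(W)\,\varphi_1(\lambda_W)\cdots\varphi_k(\lambda_W)\,\Lc_m(\lambda_W)
$$
vanishes on $\D'.$ The case $k=0$ is the statement of the theorem.

For a fixed point $z\in\D',$ the map $h\mapsto\log|h(z)|$ is a linear form on $\mathcal{U}.$ So are the values of $d\log h$ and $d\log\bar h$ on a fixed tangent vector at $z.$ Since $\Lc_1(x)=-\log|1-x|,$ the case $m=1$ follows from Proposition \ref{symbol}.

Let $m\geq2,$ and evaluate $d\Psi$ on a tangent vector at $z.$ The contribution of (\ref{type1}), or of its conjugate, is the value at $z$ of a sum of the same kind as $\Psi,$ with $\Lc_j$ in place of $\Lc_m$ and with $k+m-j$ linear forms. It vanishes by the induction hypothesis. The contribution of (\ref{type2}), or of its conjugate, vanishes by Proposition \ref{symbol} with $k+m$ factors. Hence $\Psi$ is constant.

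If $k\geq1,$ we may assume by Lemma \ref{dual} that $\varphi_1=\ord_v.$ Then only those $\lambda_W$ which have a zero or a pole along $v^{\perp}$ appear in $\Psi.$ Since $\Lc_m(0)=\Lc_m(\infty)=0,$ the function $\Psi$ tends to 0 as we approach a general point of $v^{\perp}.$ If $k=0,$ then $\Psi\circ s=-\Psi,$ with $s$ as in Lemma \ref{swap}. In both cases, the constant is 0.
\end{proof}

\subsection{The number of variables}
We will apply Lemma \ref{residue} near a point where $n+1$ of the hypersurfaces $v^{\perp}$ cross normally.

The union of $L$ and the class $\gamma_1$ is an odd indefinite unimodular lattice, so it has an orthogonal basis with 14 vectors of norm 1. We choose eight of them, $v_1,\dots,v_8.$ They lie in $R_1,$ since their norms are odd, and they lie in $L_p,$ since $p$ is odd. The orthogonal complement of their images in $\bar L$ has dimension 8 and square determinant. So it has an orthogonal basis $v_1',\dots,v_8'$ of vectors of norm $-1.$ We now take $Y$ to be the isotropic subspace spanned by the $v_i+v_i',$ for $i\leq n+1.$

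The bilinear form identifies $W_0=\bar L/Y^{\perp}$ with the dual of $Y,$ and $(v_i,v_j+v_j')=\delta_{ij}.$ Therefore $\bar v_1,\dots,\bar v_{n+1}$ is a basis of $W_0.$

\begin{lemma}\label{crossing}
The only vectors of $R$ in the $\Q$-span of $v_1,\dots,v_{n+1}$ are the $\pm v_i.$
\end{lemma}

\begin{proof}
Let $v$ be such a vector. We write $v=\sum_{i=1}^8t_iv_i,$ so that $t_i=(v,v_i),$ $\sum t_i^2=1,$ and $t_i=0$ for $i>n+1.$ For odd primes $l\neq p,$ the $t_i$ are $l$-integral, since $N_l^*=L_l.$ They are also $p$-integral. Otherwise, let $k\geq1$ be minimal such that all the $p^kt_i$ are $p$-integral. Since $p^kv\in N_p,$ we would obtain a non-trivial linear relation among $\bar v_1,\dots,\bar v_{n+1}.$

If $\gamma(v)\neq\gamma_1,$ it follows that all eight of the $t_i$ lie in $\frac12+\Z,$ which contradicts $\sum t_i^2=1.$ So $\gamma(v)=\gamma_1.$ Then the $t_i$ are integers, and $v=\pm v_i$ for some $i.$
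\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}{\rm (ii)}]
We have $\xi\in\E_n(\C(X)),$ by Proposition \ref{symbol}. By Proposition \ref{obstruction}, it suffices to show that $\Delta_n(\xi)\neq0.$

The intersection $v_1^{\perp}\cap\cdots\cap v_{n+1}^{\perp}$ is the domain attached to a quadratic space of signature $(13-n,2).$ It lies in a hypersurface $v^{\perp}$ only if $v$ is in the span of $v_1,\dots,v_{n+1}.$ By Lemma \ref{crossing}, it therefore has a point which lies on no other $v^{\perp}$ with $v\in R.$ We choose coordinates $z_1,\dots,z_{14}$ centred at this point such that $z_i=0$ defines $v_i^{\perp},$ for $i\leq n+1.$ By (\ref{orders}), on a small polydisc we have
$$
\lambda_W=w_W\prod_{i\leq n+1,\;\bar v_i\in W}z_i,
$$
where $w_W$ and $1-\lambda_W$ are holomorphic and nowhere zero.

Exactly two of the $W$ contain $\bar v_1,\dots,\bar v_n.$ One is $W_0.$ The other one, say $W_1,$ has sign $-1$ and does not contain $\bar v_{n+1}.$ We apply Lemma \ref{residue} on the part of the polydisc where $z_{n+1}\neq0.$ It shows that the restriction of $z_1\cdots z_n\sum_W\varepsilon(W)\kappa_0(\lambda_W)$ to $Z$ is
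$$
(-1)^{n-1}n!\,(z_{n+1}w_{W_0}-w_{W_1}).
$$
This function is non-zero near the origin. By Lemma \ref{formula}, we conclude that $\Delta_n(\xi)\neq0.$
\end{proof}

\section{The unit equation on modular curves}\label{sec-unit}

In this section, we prove Theorem \ref{thm2}. A single modular curve has many maps to $\Gamma(L)\backslash\D,$ and we will see that the pull-backs of $\lambda$ and $1-\lambda$ under all of them lie in a group of small rank.

We write $L=U\oplus K,$ with $K:=U\oplus E_8\oplus D_4.$ The map $w\mapsto[f+w-Q(w)e]$ identifies the tube $K\otimes\mathbb{R}+i\mathcal{C}$ with $\D,$ where $\mathcal{C}$ is one of the two cones of vectors of negative norm. Let $\mathcal{C}_0$ be a component of the complement in $\mathcal{C}$ of the hyperplanes orthogonal to the vectors of norm 1 in $K^*.$ For $\rho\in K\cap\mathcal{C}_0$ with $Q(\rho)=-\nu,$ and $\tau$ in the upper half-plane, we put
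$$
z(\tau):=f+\tau\rho+\nu\tau^2e,\qquad x_{\rho}(\tau):=\lambda([z(\tau)]).
$$
No vector of norm 1 in $L^*$ is orthogonal to all of $e,$ $f$ and $\rho.$ So this curve lies in none of the $H_i,$ and $x_{\rho}$ is a meromorphic function different from $0$ and $1.$

\begin{lemma}\label{rank}
The $x_{\rho}$ with $Q(\rho)=-\nu$ are rational functions on $X_0(\nu).$ Together with the $1-x_{\rho},$ they generate a group of rank at most $3\nu$ modulo constants.
\end{lemma}

\begin{proof}
Let $M:=U\oplus\Z\rho,$ and let $\pi:L^*\to M^*$ be the orthogonal projection. The map $w\mapsto(w,z(\tau))$ identifies $M^*$ with the set of polynomials $\nu a\tau^2+b\tau+c,$ where $a,b,c\in\Z.$ The discriminant of this polynomial is $-4\nu Q(w),$ and the class of $w$ in $M^*/M$ is given by $b\bmod 2\nu.$ Both are preserved by the usual action of $\Gamma_0(\nu)$ on binary quadratic forms. We extend this action to $V,$ letting it be trivial on $M^{\perp}.$ For $g\in\Gamma_0(\nu)$ and $v\in L^*,$ we have $gv-v=g\pi(v)-\pi(v)\in M\subseteq L.$ So $\Gamma_0(\nu)$ acts through $\Gamma(L),$ and $x_{\rho}$ is invariant under it.

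Let $P_{\nu}$ be the set of $w\in M^*$ with $0<Q(w)\leq\frac12,$ and for $w\in P_{\nu},$ let $\tau_w$ be its root in the upper half-plane. This root is simple. Since $M^{\perp}$ is positive definite, the curve meets $v^{\perp},$ for $v\in R_i,$ exactly when $\pi(v)\in P_{\nu}.$ So the pull-back of $H_i$ is
$$
\frac12\sum_{w\in P_{\nu}}m_i(w)[\tau_w],\qquad m_i(w):=\#\{v\in R_i\;:\;\pi(v)=w\}.
$$
The set $P_{\nu}$ is a finite union of $\Gamma_0(\nu)$-orbits. Hence $x_{\rho}$ omits $0,$ $1$ and $\infty$ near each cusp, and it is meromorphic there by Picard's theorem.

If $w,w'\in P_{\nu}$ are congruent modulo $M,$ then $Q(w)-Q(w')$ is an integer, and hence is 0. Translation by $w'-w$ then shows that $m_i(w)=m_i(w').$ Therefore the pull-backs of the $H_i$ lie in the $\Q$-span of $2\nu$ divisors, one for each value of $b\bmod2\nu,$ and these do not depend on $\rho.$ Since $X_0(\nu)$ has at most $\nu$ cusps, the bound on the rank follows.
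\end{proof}

\begin{lemma}\label{distinct}
There is a non-empty open cone $\mathcal{C}_1\subseteq\mathcal{C}_0$ such that the functions $x_{\rho},$ for $\rho\in K\cap\mathcal{C}_1,$ are non-constant and pairwise distinct.
\end{lemma}

\begin{proof}
We use the product expansion in \cite[Theorem 13.3]{bor}. For $\alpha\in K^*,$ let $c(\alpha):=c_{\alpha}(-Q(\alpha))$ be the corresponding coefficient of (\ref{input}). Let $\Sigma$ be the set of $\alpha\in K^*$ which are positive on $\mathcal{C}_0$ and satisfy $c(\alpha)\neq0.$ If the imaginary part of $w$ lies in $\mathcal{C}_0$ and has sufficiently negative norm, then
$$
\lambda=a_0\,e^{2\pi i(\alpha_0,w)}\prod_{\alpha\in\Sigma}\big(1-e^{2\pi i(\alpha,w)}\big)^{c(\alpha)},
$$
for a constant $a_0\neq0$ and a vector $\alpha_0.$

The set $\Sigma$ contains, up to sign, every vector of $R_1\cap K^*.$ These are the vectors of norm 1 in an odd unimodular lattice of signature $(13,1),$ so $\Sigma$ spans $K\otimes\Q.$ Moreover, the vectors of $\Sigma$ have norm at most 1, and the orthogonal complement of a vector of $\mathcal{C}$ is positive definite. So, given a compact subset of $\mathcal{C}_0$ and a bound, only finitely many $\alpha\in\Sigma$ take a value below this bound on this subset.

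We choose $\rho_0\in\mathcal{C}_0$ such that the numbers $(\alpha,\rho_0),$ for $\alpha\in K^*,$ are distinct. Let $\alpha_1,\alpha_2,\dots$ be the elements of $\Sigma,$ in increasing order of $(\alpha,\rho_0),$ and let $k$ be such that $\alpha_1,\dots,\alpha_k$ span $K\otimes\Q.$ By the finiteness above, the inequalities
$$
(\alpha_1,\rho)<\cdots<(\alpha_k,\rho)<(\alpha_j,\rho)\qquad(j>k)
$$
hold on an open cone $\mathcal{C}_1\subseteq\mathcal{C}_0$ which contains $\rho_0.$ For $\rho\in K\cap\mathcal{C}_1,$ we have
$$
x_{\rho}=a_0\,q^{(\alpha_0,\rho)}\prod_{j\geq1}(1-q^j)^{d_j},\qquad d_j:=\sum_{\alpha\in\Sigma,\;(\alpha,\rho)=j}c(\alpha),
$$
with $q=e^{2\pi i\tau}.$ The exponents $d_j$ are determined by $x_{\rho},$ and the first $k$ indices $j$ with $d_j\neq0$ are $(\alpha_1,\rho),\dots,(\alpha_k,\rho).$ So $x_{\rho}$ is not constant, and it determines $\rho.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
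Since $K$ has rank 14, the number of $\rho\in K\cap\mathcal{C}_1$ with $-Q(\rho)\leq r/3$ is $\gg r^7.$ So for some integer $\nu\leq r/3,$ there are $\gg r^6$ of them with $Q(\rho)=-\nu.$ Let $C:=X_0(\nu),$ and let $G$ be generated by $\C^{\times}$ and the corresponding functions $x_{\rho}$ and $1-x_{\rho}.$ The rank of $G/\C^{\times}$ is at most $r,$ by Lemma \ref{rank}. The solutions $(x_{\rho},1-x_{\rho})$ are non-constant and distinct, by Lemma \ref{distinct}.
\end{proof}

\end{document}
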